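\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\zd}{z^{\dagger}}

\title{Local quantum field theories with soliton scattering.\\ Modular nuclearity at all distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a special coupling, the hyperbolic relativistic Calogero-Moser particles scatter like sine-Gordon solitons. We construct a local quantum field theory that has these particle systems as its soliton sectors. The construction rests on a criterion for a factorizing $S$-matrix to satisfy the modular nuclearity condition at every distance. It yields asymptotically complete local nets, with observables in arbitrarily small regions, for the $S$-matrices of the repulsive sine-Gordon model, the sinh-Gordon model and the $O(N)$ sigma models, $N\ge3$. We also prove nuclearity at large distances for all regular $S$-matrices, which removes the intertwiner hypothesis of Alazzawi and Lechner.
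\end{abstract}

\tableofcontents

\section{Introduction}

Halln\"as and Ruijsenaars \cite{HR19} proved that the joint eigenfunctions of the hyperbolic relativistic Calogero-Moser Hamiltonians have factorized asymptotics. For one value of the coupling, the two-body amplitude is that of a pair of sine-Gordon solitons \cite{ZZ79}. This supports the expectation that the particle systems describe the soliton sectors of a local quantum field theory \cite{R01}. On the particle side, unitarity of the eigenfunction transform has since been established \cite{BDKK3}. On the field side, as far as we know, no local theory with the sine-Gordon $S$-matrix has been constructed away from the free fermion point. Here we construct one throughout the repulsive regime, by a method that covers other factorizing $S$-matrices too.

We use the operator-algebraic approach to inverse scattering of Schroer \cite{S97}, Buchholz and Lechner \cite{BL04,L08}. It reduces the existence of local observables to the nuclearity of certain maps $\Xi(s)$, where $s$ is the size of the localization region. Nuclearity for all $s>0$ is known for the constant scalar $S$-matrices $\pm1$ \cite{BL04,L05}. For scalar $S$ with $S(0)=-1$, the theorem of \cite{L08}, as corrected in \cite{AL17}, gives nuclearity above a minimal distance. Alazzawi and Lechner \cite{AL17} extended this to matrix-valued $S$ under an intertwiner hypothesis, which they verified for a class of diagonal $S$-matrices and left open for the $O(N)$ models. Thus two questions remained: whether non-diagonal models have any local observables, and whether a minimal size is needed.

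Stating our results requires some notation, which we take from \cite{LS14,AL17}. Fix a mass $m>0$, a space $\cK=\C^d$ and an involution $\alpha\mapsto\bar\alpha$ of $\{1,\dots,d\}$. By a \emph{regular $S$-matrix} we mean a bounded holomorphic ${\rm End}(\cK\otimes\cK)$-valued function on a strip $-\kappa<\im\zeta<\pi+\kappa$, $\kappa\in(0,1]$, such that for real arguments
\begin{gather}
S(\theta)^*=S(\theta)^{-1}=S(-\theta),\label{ax1}\\
S_{12}(\theta)S_{23}(\theta+\theta')S_{12}(\theta')=S_{23}(\theta')S_{12}(\theta+\theta')S_{23}(\theta),\\
S^{\alpha\beta}_{\alpha'\beta'}(\theta)=S^{\bar\beta'\bar\alpha'}_{\bar\beta\bar\alpha}(\theta),\qquad
S^{\alpha\beta}_{\alpha'\beta'}(i\pi-\theta)=S^{\bar\alpha'\alpha}_{\beta'\bar\beta}(\theta).\label{ax3}
\end{gather}
The $n$-particle space $\cH_n$ consists of the $\Psi\in L^2(\R^n,\cK^{\otimes n})$ obeying
\be\label{exch}
\Psi(\dots,\theta_j,\theta_{j+1},\dots)=S_{j,j+1}(\theta_{j+1}-\theta_j)\Psi(\dots,\theta_{j+1},\theta_j,\dots),\qquad 1\le j<n.
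\ee
The right-hand sides generate a unitary representation of the symmetric group, and its mean $P_n$ is the projection onto $\cH_n$. The space $\cH=\bigoplus_n\cH_n$ has a vacuum $\Omega$ and carries the usual representation $U$ of the Poincar\'e group, a particle with rapidity $\theta$ having energy-momentum $m(\cosh\theta,\sinh\theta)$.

For $\xi\in\cH_1$ and $\Psi\in\cH_{n-1}$, put $\zd(\xi)\Psi\equiv\sqrt n\,P_n(\xi\otimes\Psi)$, and let $z(\xi)$ be the adjoint. For $\xi$ in the $\cK$-valued Hardy space $H^2$ of the strip $0<\im\zeta<\pi$, define
\be
\phi(\xi)\equiv\zd(\xi)+z(\xi^\sharp),\qquad (\xi^\sharp)^\alpha(\theta)\equiv\overline{\xi^{\bar\alpha}(\theta+i\pi)}.
\ee
When $\xi=\xi^\sharp$, this operator is essentially self-adjoint on the finite-particle vectors. Let $\cM$ be the commutant of the resulting unitaries $\exp(i\phi(\xi))$. It is the algebra of the right wedge $W_R=\{x_1>|x_0|\}$. Writing $\cM(x)$ for its translates, one obtains a local, Poincar\'e covariant net by setting
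\be\label{net}
\cA(\cO)\equiv\cM(x)\cap\cM(y)',\qquad \cO=(W_R+x)\cap(-W_R+y),\quad y-x\in W_R.
\ee
We call the proper distance from $x$ to $y$ the width of the double cone $\cO$. A priori, $\cA(\cO)$ might contain only scalars.

We rely on the following two known facts.

\medskip\noindent
(F1) \cite{BL04,LS14,AL17} The vacuum is cyclic and separating for $\cM$, and $\cM(x)\subset\cM$ for $x\in W_R$. The modular operator acts by $(\Delta^{it}\Psi)_n(\theta)=\Psi_n(\theta_1+2\pi t,\dots,\theta_n+2\pi t)$.

\medskip\noindent
Let $U(s)$ be the spatial translation by $s>0$, and set
\be
\Xi(s):\cM\to\cH,\qquad A\mapsto\Delta^{1/4}U(s)A\Omega.
\ee
Its components $\Xi_n(s):\cM\to\cH_n$ are
\be\label{Xin}
(\Xi_n(s)A)(\theta)=(\Delta^{1/4}A\Omega)_n(\theta)\prod_{j=1}^n e^{-ms\cosh\theta_j}.
\ee
A map $\Xi$ is nuclear if it can be written as $\sum_i\ell_i(\cdot)v_i$ with $\sum_i\|\ell_i\|\,\|v_i\|<\infty$. The infimum of these sums is denoted by $\|\Xi\|_1$.

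\medskip\noindent
(F2) \cite{BL04,L08,AL17} Suppose that $\Xi(s)$ is nuclear for all $s>s_0\ge0$. Then for every double cone of width greater than $s_0$, the algebra $\cA(\cO)$ is a type III$_1$ factor with cyclic vector $\Omega$. Moreover, for one-particle vectors $\xi_1,\dots,\xi_n$ with separated, increasing rapidity supports, the outgoing and incoming Haag-Ruelle states are
\be\label{HRs}
\sqrt{n!}\,P_n(\xi_1\otimes\dots\otimes\xi_n),\qquad \sqrt{n!}\,P_n(\xi_n\otimes\dots\otimes\xi_1),
\ee
respectively. Hence the theory is asymptotically complete, and its scattering is factorized with two-body $S$-matrix $S$.

\medskip
Section \ref{S2} contains holomorphy properties and bounds for the wave functions in \eqref{Xin}. From these we deduce in Theorem \ref{Tlarge} that, for \emph{every} regular $S$-matrix, $\Xi(s)$ is nuclear when $s$ is large.

Our main result, Theorem \ref{Tall}, involves the Wigner-Smith matrix $-iS^{-1}S'$, which is self-adjoint on the real line. We call a regular $S$-matrix \emph{admissible} if $S(0)=-1$ and there is a real, even, bounded, continuous and integrable function $g$ with
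\be\label{adm}
-iS(\theta)^{-1}S'(\theta)\le g(\theta),\qquad 2\pi-\hat g(\omega)\ge c\min(1,\omega^2),\qquad \theta,\omega\in\R,
\ee
for some $c>0$. Here $\hat g(\omega)=\int e^{i\omega\theta}g(\theta)d\theta$. The second inequality is automatic when $g\ge0$ and $\int g\le2\pi$. For admissible $S$ and every $s>0$, we prove
\be\label{main}
\|\Xi_n(s)\|_1\le\exp\Big(-\frac{c\,n^2}{\log^3n}+Cn\log n\Big),\qquad n\ge2,
\ee
with positive constants depending on $S$ and $ms$. Thus (F2) applies with $s_0=0$. In Section \ref{S4} we show that the repulsive sine-Gordon, the sinh-Gordon and the $O(N)$ sigma model $S$-matrices are admissible. We then identify the soliton sectors of the sine-Gordon net with the particle systems of \cite{HR19}.

The mechanism behind \eqref{main} is a balance of charges. As a function of one complex rapidity, the logarithm of the norm of a wave function acquires a positive charge $2\pi$ at each of the other rapidities, since $S(0)=-1$ forces a zero there. Passing that rapidity costs a negative line charge of density at most $g$. Under \eqref{adm} the resulting pair energy is positive definite, and this suppresses large particle numbers. Only norms of vectors enter, so it does not matter whether $S$ is diagonal.

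The holomorphy in Section \ref{S2} goes back to \cite{L08,AL17}; we give a short proof of the version we need. The rate $n^2/\log^3n$ was found by Kozlowski \cite{K23} for the explicit sinh-Gordon form factor series, by an equilibrium measure analysis. The estimate \eqref{main} holds uniformly over a whole wedge algebra and uses no formulas for form factors. For the $O(N)$ models, $1-\hat g/2\pi$ is the kernel of the Bethe ansatz equation in an external field \cite{HN90}.

Throughout, the models are specified by their $S$-matrices. We do not construct point-like fields or compare the nets with lattice or Euclidean constructions. Bound state poles, which occur in the attractive sine-Gordon regime, are excluded.

\section{Holomorphy and a priori bounds}\label{S2}

In this section $S$ is any regular $S$-matrix, $n\ge1$, and $A\in\cM$ satisfies $\|A\|\le1$. The letter $C$ denotes constants depending only on $S$. Inner products are antilinear in the first argument.

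The wave functions may be singular where two rapidities differ by $i\pi$. To remove these singularities, we introduce the symmetric function
\be
R(\zeta)\equiv\prod_{j<k}\frac{(\zeta_j-\zeta_k)^2+\pi^2}{(\zeta_j-\zeta_k)^2+(\pi+1/n)^2}.
\ee
Splitting each quotient into two linear fractional factors, one finds
\be\label{Rb}
|R(\zeta)|\le1\ \ \text{if all }|\im\zeta_j|\le\frac\pi2+\frac1{4n},\qquad R(\theta)\ge e^{-n/2}\ \ \text{on }\R^n.
\ee
We study
\be\label{chi}
\chi(\theta)\equiv R(\theta)e^{-\theta\cdot\theta}(\Delta^{1/4}A\Omega)_n(\theta),\qquad \hat\chi(x)\equiv\int_{\R^n}e^{ix\cdot\theta}\chi(\theta)d\theta.
\ee
The function $\chi$ depends linearly on $A$ and satisfies \eqref{exch}. Its norm is at most $1$, because $\|\Delta^{1/4}A\Omega\|^2\le\|A\Omega\|\,\|A^*\Omega\|$. We also need the cubes $B_\rho\equiv[-\rho,\rho]^n$ and the simplex
\be
\Sigma\equiv\{\lambda\in\R^n\mid-\pi/2\le\lambda_1\le\dots\le\lambda_n\le\pi/2\}.
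\ee
Its vertices $\lambda^{(k)}$, $k=0,\dots,n$, have $k$ entries $-\pi/2$ followed by $n-k$ entries $\pi/2$.

\begin{lemma}\label{LF}
For all $\lambda\in\Sigma$ and $x\in\R^n$, we have $e^{\lambda\cdot x}\|\hat\chi(x)\|\le(Cn)^n$.
\end{lemma}

\begin{proof}
For $h=\xi_1\otimes\dots\otimes\xi_n$ with $\xi_j\in H^2$, put
\[
\Phi_k\equiv\zd(\xi_{k+1})\cdots\zd(\xi_n)\Omega,\qquad
\Psi_k\equiv\zd(\xi_k^\sharp)\cdots\zd(\xi_1^\sharp)\Omega,\qquad
\Lambda_k(h)\equiv\langle\Phi_k,A\Psi_k\rangle.
\]
Then $\Lambda_k$ is antilinear in each $\xi_j$, we have $\Lambda_0(h)=\sqrt{n!}\,\langle h,(A\Omega)_n\rangle$, and
\be\label{Lb}
|\Lambda_k(h)|\le\sqrt{n!}\,\prod_{j\le k}\|\xi_j(\cdot+i\pi)\|\prod_{j>k}\|\xi_j\|.
\ee
The definition of $\cM$ gives $\langle\phi(\xi)\Phi,A\Psi\rangle=\langle\Phi,A\phi(\xi^\sharp)\Psi\rangle$ for finite-particle vectors, first when $\xi=\xi^\sharp$ and then for all $\xi\in H^2$ by linearity. Therefore,
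\be\label{step}
\Lambda_{k-1}(h)-\Lambda_k(h)=\langle\Phi_k,Az(\xi_k)\Psi_{k-1}\rangle-\langle z(\xi_k^\sharp)\Phi_k,A\Psi_{k-1}\rangle.
\ee

We extend these relations to integrals of product functions that converge absolutely in the product of the $H^2$-norms. Each term on the right of \eqref{step} has the form ${\rm Tr}(AT)$ with $T$ of rank one, and the integrals of these operators converge in trace norm. Now write out the projections $P_j$ as sums over permutations. In $z(\xi_k)\Psi_{k-1}$, every summand has $\xi_k$ and some $\xi_j^\sharp$, $j<k$, evaluated at the same rapidity. Thus the integral kernel of the first operator $T$ involves only bounded $S$-matrix factors and the values of $h$ on the hyperplanes $\zeta_j-\zeta_k=i\pi$, $j<k$. Likewise, the second kernel involves $h$ only on the hyperplanes $\zeta_k-\zeta_j=i\pi$, $j>k$. Consequently, $\Lambda_0(h)=\Lambda_k(h)$ for all $k$ whenever $h$ vanishes on all these hyperplanes.

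Fix $x\in\R^n$ and a standard basis vector $e$ of $\cK^{\otimes n}$, and choose
\[
f(\zeta)\equiv R(\zeta)e^{-\zeta\cdot\zeta-ix\cdot\zeta}e,\qquad h(\zeta)\equiv f(\zeta_1-i\pi/2,\dots,\zeta_n-i\pi/2).
\]
This $h$ has the required zeros. On $\R^n$ it equals $\Delta^{1/4}f$, where $\Delta$ is extended to all of $L^2$ by the formula in (F1). Hence $\Lambda_0(h)=\sqrt{n!}\,\langle e,\hat\chi(x)\rangle$. By \eqref{Rb} and contour shifts,
\[
R(\zeta)e^{-\zeta\cdot\zeta/2}=\int_{\R^n}r(t)e^{it\cdot\zeta}dt,\qquad
|r(t)|\le C^n\exp\Big(-\Big(\frac\pi2+\frac1{4n}\Big)\sum_j|t_j|\Big).
\]
So $f$ is an integral of products of the functions $\exp(i(t_j-x_j)\zeta_j-\zeta_j^2/2)$. Their $L^2$-norms on the lines $\im\zeta_j=\pm\pi/2$ are at most $C\exp(\pi(|t_j|\pm x_j)/2)$. Applying \eqref{Lb} and integrating over $t$, we get
\[
|\langle e,\hat\chi(x)\rangle|\le(Cn)^n\exp(-\lambda^{(k)}\cdot x),\qquad k=0,\dots,n.
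\]
There are $d^n$ basis vectors, so this proves the lemma at the vertices of $\Sigma$. The general case follows by convexity.
\end{proof}

The point $\lambda=0$ lies on the boundary of $\Sigma$. We now use \eqref{exch} to obtain a full neighborhood of it. Set
\be
\nu(\lambda)^2\equiv(2\pi)^{-n}\int_{\R^n}e^{2\lambda\cdot x}\|\hat\chi(x)\|^2dx,\qquad \delta\equiv\frac\kappa{8n}.
\ee
The function $\log\nu$ is convex, and $\nu(0)\le1$. Over any open set on which $\nu$ is finite, $\chi$ has a holomorphic continuation whose $L^2$-norm on $\R^n+i\lambda$ is $\nu(\lambda)$.

Iterating \eqref{exch}, we have $\chi(\theta)=S^\sigma(\theta)\chi(\sigma\theta)$ for each permutation $\sigma$, where $S^\sigma$ is a product of fewer than $n^2$ factors $S(\theta_j-\theta_k)$. Unitarity and Cauchy's estimate give $\|S(\theta+iy)\|\le1+C|y|$ for $|y|\le\kappa/2$. Therefore,
\be\label{Ssig}
\|S^\sigma(\zeta)\|\le C^n\quad\text{if all }|\im(\zeta_j-\zeta_k)|\le4\delta.
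\ee

\begin{proposition}\label{Phol}
(a) We have $\nu\le C^n$ on $B_\delta$.

(b) The function $\chi$ is holomorphic in the tube over the interior of $\frac14\Sigma+B_{\delta/8}$, and $\|\chi(\zeta)\|\le(Cn)^{3n}$ there. The $j$th relation \eqref{exch} holds at all points of $\R^n+\frac i4\Sigma$ with $\im\zeta_j=\im\zeta_{j+1}$.
\end{proposition}

\begin{proof}
Lemma \ref{LF} shows that
\be\label{nub}
\nu(\lambda)\le(Cn)^n\rho^{-n/2}\quad\text{whenever }\lambda+B_\rho\subset\Sigma.
\ee
The barycenter $\lambda^*$ of $\Sigma$ has increasing entries with sum zero, and $\lambda^*+B_{\pi/(2n+2)}\subset\Sigma$. Hence $\nu\le(Cn)^{2n}$ on $\Sigma^*\equiv\frac12(\Sigma+\lambda^*)$. With $t\equiv4\delta/\pi$, convexity yields $\nu\le(Cn)^{2nt}\le C^n$ on $t\Sigma^*$.

Let $\lambda$ be such that $\sigma\lambda\in t\Sigma^*$. The $L^2$-valued function $w\mapsto\chi(\cdot+w\lambda)$, $w\in\R$, equals $S^\sigma(\cdot+w\lambda)\chi(\sigma\cdot+w\sigma\lambda)$. The latter is continuous for $0\le\im w\le1$ and holomorphic in the interior. By the spectral theorem for the translation group and \eqref{Ssig}, we deduce $\nu(\lambda)\le C^n\nu(\sigma\lambda)$. So $\nu\le C^n$ on the convex hull of the permuted copies of $t\Sigma^*$.

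If $x_1\le\dots\le x_n$ and exactly $k$ entries are negative, then $\lambda^*\cdot x\ge0$, whence
\[
\tfrac12(\lambda^{(k)}+\lambda^*)\cdot x\ge\tfrac\pi4\sum_j|x_j|.
\]
Comparing support functions, we see that this convex hull contains $B_{t\pi/4}=B_\delta$. This proves (a).

For $\lambda\in\frac14\Sigma$ and $\mu\in B_{\delta/4}$, write
\[
\lambda+\mu=\tfrac12(2\lambda+\delta\lambda^*/\pi)+\tfrac12(2\mu-\delta\lambda^*/\pi).
\]
The second vector in brackets lies in $B_\delta$. The first satisfies the condition in \eqref{nub} with $\rho=\delta/(2n+2)$. Hence $\nu\le(Cn)^{2n}$ on $\frac14\Sigma+B_{\delta/4}$. Fourier inversion and the Schwarz inequality now give the pointwise bound, at the cost of a factor $(C/\delta)^{n/2}$. Finally, the $j$th relation \eqref{exch} continues analytically to the tube over the interior of $\{\lambda\in\frac14\Sigma\mid\lambda_j=\lambda_{j+1}\}+B_{\delta/8}$. Indeed, this set is convex, contains $0$, and is invariant under the transposition involved.
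\end{proof}

\section{Nuclearity}\label{S3}

By \eqref{Xin}, \eqref{Rb} and \eqref{chi}, we have $\Xi_n(s)A=w\chi$, with a symmetric weight satisfying
\be\label{w}
0<w(\theta)\le e^{n/2}\prod_j e^{\theta_j^2-ms\cosh\theta_j}\le e^{n/2}\,Y(s)^n\prod_je^{-|\theta_j|}.
\ee
Here
\be
Y(s)\equiv\sup_{\theta\in\R}\exp(\theta^2+|\theta|-ms\cosh\theta)
\ee
is finite for $s>0$ and tends to $0$ as $s\to\infty$.

We expand $\chi$ on boxes with side of order $1/n$. There are roughly $n^n$ relevant boxes, but only exponentially many up to permutations. The next proposition exploits this.

\begin{proposition}\label{Pexp}
For every regular $S$-matrix, $s>0$ and $n\ge1$, there is an expansion $\Xi_n(s)=\sum_i\ell_i(\cdot)v_i$ with
\be\label{half}
\sum_i(\|\ell_i\|\,\|v_i\|)^{1/2}\le(CY(s))^{n/2},
\ee
where $C$ depends only on $S$.
\end{proposition}

\begin{proof}
For $l\in\Z^n$, let $I_l$ be the real cube with center $l\delta/2$ and side $\delta/2$, and let $D_l$ be the polydisc with the same center and radii $\delta$. Call $l$ ordered if $l_1\le\dots\le l_n$, and let $M_l$ be the number of distinct rearrangements of $l$.

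Each point lies in at most $4^n$ polydiscs. By \eqref{Ssig}, the integral of $\|\chi\|^2$ over $D_l$ is at most $C^n$ times the integral over any permuted polydisc. Thus Proposition \ref{Phol}(a) entails
\[
M_l\int_{D_l}\|\chi\|^2\le C^n\int_{B_\delta}\nu(\lambda)^2d\lambda\le(C\delta)^n.
\]
Expand $\chi$ on $D_l$ in the orthogonal functions $p_{l,k}\,e$, where $e$ runs over the standard basis of $\cK^{\otimes n}$ and
\[
p_{l,k}(\zeta)\equiv\prod_j(\zeta_j/\delta-l_j/2)^{k_j},\qquad k\in\N^n.
\]
The coefficients $\ell_{l,k,e}(A)$ are linear in $A$, and the previous bound gives
\be\label{ellb}
\|\ell_{l,k,e}\|\le C^n\delta^{-n/2}M_l^{-1/2}\prod_j(k_j+1)^{1/2}.
\ee

Every $\Psi\in\cH_n$ satisfies $\Psi=\sum_{l\ \rm ordered}M_lP_n(1_{I_l}\Psi)$. Moreover, for any $f\in L^2$ supported in $I_l$, only the stabilizer of $l$ contributes to $\langle f,P_nf\rangle$, so $\|P_nf\|^2\le\|f\|^2/M_l$. We therefore have an expansion of $\Xi_n(s)$ over ordered $l$, with the functionals above and the vectors $v_{l,k,e}\equiv M_lP_n(1_{I_l}\,w\,p_{l,k}\,e)$. These obey
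\be\label{vb}
\|v_{l,k,e}\|\le M_l^{1/2}\delta^{n/2}4^{-k_1-\dots-k_n}\sup_{I_l}w.
\ee

The powers of $M_l$ and $\delta$ cancel in the product of \eqref{ellb} and \eqref{vb}. Summing the square roots over $k$ and $e$ and using \eqref{w}, we bound the left-hand side of \eqref{half} by
\[
(CY(s))^{n/2}\sum_{l\ \rm ordered}\prod_{j=1}^ne^{-|l_j|\delta/4}
\le(CY(s))^{n/2}\,2^n\prod_{l\in\Z}\big(1-\tfrac12e^{-|l|\delta/4}\big)^{-1}.
\]
The infinite product is at most $e^{C/\delta}$. Since $1/\delta=8n/\kappa$, the assertion follows.
\end{proof}

In particular, $\|\Xi_n(s)\|_1\le(CY(s))^n$, and $\Xi_0(s)$ has rank one. Summing over $n$, we obtain our first theorem.

\begin{theorem}\label{Tlarge}
For every regular $S$-matrix there is an $s_0<\infty$ such that $\Xi(s)$ is nuclear for all $s>s_0$. Hence the conclusions of {\rm(F2)} hold with this $s_0$.
\end{theorem}

To reach small $s$, we need a gain that beats every exponential in $n$. Assume from now on that $S$ is admissible. Consider the Green function
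\be\label{Green}
\cG(\zeta)\equiv-\log|\tanh2\zeta|
\ee
of the strip $|\im\zeta|<\pi/8$, and the potential
\be\label{V}
V(\zeta)\equiv\cG(\zeta)-\frac1{2\pi}\int_\R g(t)\,\cG(\zeta-t)dt.
\ee
The difference $V-\cG$ is bounded and continuous on the closed strip, and $V$ vanishes on its boundary. Writing $\zeta=\theta+iy$, we have, as distributions,
\be\label{lapV}
(\partial_\theta^2+\partial_y^2)V=-2\pi\delta_0(\theta)\delta_0(y)+g(\theta)\delta_0(y).
\ee

\begin{proposition}\label{Ppair}
Let $S$ be admissible. For $\theta\in\R^n$ with distinct entries, we have
\be\label{pair}
\|\chi(\theta)\|\le(Cn)^{3n}\exp\Big(-\sum_{j<k}V(\theta_j-\theta_k)\Big).
\ee
\end{proposition}

\begin{proof}
For $\zeta\in\C^n$ with all $|\im\zeta_j|\le\pi/8$, put $L(\zeta)\equiv\log\|\chi(\zeta')\|$, where $\zeta'$ is a rearrangement of $\zeta$ with non-decreasing imaginary parts. By Proposition \ref{Phol}(b) and unitarity, $L$ does not depend on the choice of $\zeta'$, and $L\le3n\log(Cn)$. If two entries coincide, we can make them adjacent, and then \eqref{exch} with $S(0)=-1$ shows that $L=-\infty$.

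Fix $j$, and fix $\zeta_1,\dots,\zeta_{j-1}$ on the lines $\im\zeta=\pm\pi/8$. For one complex variable $\zeta$, set
\[
f(\zeta)\equiv L(\zeta_1,\dots,\zeta_{j-1},\zeta,\theta_{j+1},\dots,\theta_n).
\]
It suffices to prove
\be\label{one}
f(\theta_j)\le\sup_{\im\zeta=\pm\pi/8}f(\zeta)-\sum_{k>j}V(\theta_j-\theta_k).
\ee
Indeed, applying this for $j=1,\dots,n$ in turn moves all variables to the boundary lines and yields \eqref{pair}. We may assume $f(\theta_j)>-\infty$.

Let $\zeta^\pm$ list those of $\zeta_1,\dots,\zeta_{j-1}$ with imaginary part $\pm\pi/8$, and define
\[
\varphi_-(\zeta)\equiv\chi(\zeta^-,\zeta,\theta_{j+1},\dots,\theta_n,\zeta^+),\qquad
\varphi_+(\zeta)\equiv\chi(\zeta^-,\theta_{j+1},\dots,\theta_n,\zeta,\zeta^+).
\]
Then $\varphi_\pm$ is holomorphic in a neighborhood of the strip $0\le\pm\im\zeta\le\pi/8$, and $f=\log\|\varphi_\pm\|$ on that strip. In particular, $f$ is subharmonic off the real line. For real $\theta$, the exchange relations give
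\[
\varphi_+(\theta)=T(\theta)\varphi_-(\theta),\qquad T(\theta)\equiv S(\theta-\theta_n)\cdots S(\theta-\theta_{j+1}),
\]
each factor acting on the appropriate pair of slots. The matrix $T$ is unitary, and $-iT^{-1}T'$ is a sum of unitary conjugates of the matrices $-i(S^{-1}S')(\theta-\theta_k)$, $k>j$.

Let $Z$ be the discrete set of real zeros of $\varphi_-$. It contains $\theta_{j+1},\dots,\theta_n$. At a real point $\theta\notin Z$, the function $f$ is continuous, and the jump of its normal derivative is
\[
\partial_y\log\|\varphi_+\|-\partial_y\log\|\varphi_-\|
=-\frac{\langle\varphi_-,-iT^{-1}T'\varphi_-\rangle}{\|\varphi_-\|^2}\ge-\sum_{k>j}g(\theta-\theta_k),
\]
by \eqref{adm}. Comparing with \eqref{lapV}, we conclude that
\[
F(\zeta)\equiv f(\zeta)+\sum_{k>j}V(\zeta-\theta_k)
\]
is subharmonic on the strip $|\im\zeta|<\pi/8$ with $Z$ removed.

Furthermore, $F$ is bounded above, since the zeros of $\varphi_\pm$ at $\theta_k$ compensate the logarithmic poles of $V(\zeta-\theta_k)$. Hence the points of $Z$ are removable singularities. On the boundary lines, $F=f$. The maximum principle for subharmonic functions bounded above on a strip now gives \eqref{one}.
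\end{proof}

The pair sum in \eqref{pair} is estimated in Appendix \ref{App}. With that estimate we can prove the main result.

\begin{theorem}\label{Tall}
Let $S$ be admissible. Then \eqref{main} holds, and $\Xi(s)$ is nuclear for every $s>0$. Consequently, for every double cone $\cO$ the algebra $\cA(\cO)$ is a type III$_1$ factor with cyclic vector $\Omega$. The net is asymptotically complete and has the factorized $S$-matrix generated by $S$.
\end{theorem}

\begin{proof}
In this proof, constants may depend on $ms$ and $g$. By \eqref{w},
\[
w(\theta)\le C^n\prod_j\exp(-|\theta_j|-\tfrac12ms\cosh\theta_j).
\]
Combining this with Proposition \ref{Ppair} and Theorem \ref{Tapp} for $\mu=ms/2$, and integrating over $\theta$, we obtain the operator norm bound
\be\label{opn}
\|\Xi_n(s)\|\le\exp(-cn^2/\log^3n+Cn\log n),\qquad n\ge2.
\ee

Next, order the expansion of Proposition \ref{Pexp} so that $\tau_i\equiv\|\ell_i\|\,\|v_i\|$ is non-increasing, and put $K\equiv(CY(s))^{n/2}$. Then $\tau_i^{1/2}\le K/i$, so $\sum_{i>r}\tau_i\le K^2/r$. Let $\Pi$ be the orthogonal projection onto the span of $v_1,\dots,v_r$. It follows that
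\[
\|\Xi_n(s)\|_1\le\|\Pi\,\Xi_n(s)\|_1+\|(1-\Pi)\Xi_n(s)\|_1\le r\|\Xi_n(s)\|+K^2/r.
\]
We may assume $\Xi_n(s)\ne0$. Since $\|\Xi_n(s)\|\le K^2$, the choice $r=\lceil K\|\Xi_n(s)\|^{-1/2}\rceil$ gives
\[
\|\Xi_n(s)\|_1\le3K\|\Xi_n(s)\|^{1/2}.
\]
Thus \eqref{opn} implies \eqref{main}. The bounds \eqref{main} are summable, and $\Xi_0(s)$, $\Xi_1(s)$ are nuclear. So $\Xi(s)$ is nuclear, and the remaining assertions follow from (F2).
\end{proof}

\section{Models and particle systems}\label{S4}

We consider three families of $S$-matrices. The identities \eqref{ax1}--\eqref{ax3} are classical for all of them \cite{ZZ79,LS14}.

The scalar sinh-Gordon $S$-matrix is
\be\label{shG}
S(\theta)=\frac{\sinh\theta-i\gamma}{\sinh\theta+i\gamma},\qquad 0<\gamma\le1.
\ee

For the sine-Gordon model we have $d=2$, with indices $\pm$ exchanged by conjugation. The repulsive regime $4\pi<\beta^2<8\pi$ corresponds to $p=\beta^2/(8\pi-\beta^2)\in(1,\infty)$. The soliton-soliton amplitude is
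\be\label{S0}
S_0(\theta)\equiv-\exp\Big(i\int_0^\infty k_p(\omega)\sin(\omega\theta)\frac{d\omega}\omega\Big),\qquad
k_p(\omega)\equiv\frac{\sinh((p-1)\pi\omega/2)}{\sinh(p\pi\omega/2)\cosh(\pi\omega/2)}.
\ee
The matrix $S$ acts as $S_0$ on $e_\pm\otimes e_\pm$. On $e_+\otimes e_-+e_-\otimes e_+$ and $e_+\otimes e_--e_-\otimes e_+$ it acts, respectively, as
\be\label{sG}
S_0(\theta)\frac{\sinh((i\pi+\theta)/2p)}{\sinh((i\pi-\theta)/2p)},\qquad
S_0(\theta)\frac{\cosh((i\pi+\theta)/2p)}{\cosh((i\pi-\theta)/2p)}.
\ee

For the $O(N)$ sigma model, $N\ge3$, we have $d=N$ and $\bar\alpha=\alpha$. Put $\varepsilon\equiv2\pi/(N-2)$. On symmetric traceless tensors, $S$ acts as
\be\label{ST}
S_T(\theta)\equiv-\exp\Big(2i\int_0^\infty\frac{e^{-\varepsilon\omega}+e^{-\pi\omega}}{1+e^{-\pi\omega}}\sin(\omega\theta)\frac{d\omega}\omega\Big).
\ee
This is the Malmst\'en integral for the usual quotient of gamma functions. On antisymmetric tensors and on the singlet, $S$ acts, respectively, as
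\be\label{ON}
S_T(\theta)\frac{i\varepsilon+\theta}{i\varepsilon-\theta},\qquad
S_T(\theta)\frac{i\varepsilon+\theta}{i\varepsilon-\theta}\,\frac{i\pi+\theta}{i\pi-\theta}.
\ee

\begin{theorem}\label{Tmod}
The sinh-Gordon $S$-matrix, the sine-Gordon $S$-matrix for $1<p<\infty$, and the $O(N)$ $S$-matrix for $N\ge3$ are admissible. Hence Theorem \ref{Tall} applies to each of them.
\end{theorem}

\begin{proof}
In each case the formulas show that $S(0)=-1$ and that $S$ is bounded and holomorphic near the real line. The same holds on $0\le\im\theta\le\pi$. This is clear for \eqref{shG}, and it is known for the $O(N)$ models \cite{LS14}. For the sine-Gordon model it follows from \eqref{S0}--\eqref{sG} on $0\le\im\theta\le3\pi/4$, and from crossing on the remainder. By crossing again, $S$ is regular. The eigenvectors do not depend on $\theta$, so the eigenvalues of $-iS^{-1}S'$ are the derivatives of the eigenphases.

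For \eqref{shG} we take $g=-iS'/S=2\gamma\cosh\theta/(\sinh^2\theta+\gamma^2)$. This is positive and has integral $2\pi$.

In \eqref{sG}, the phases of the two factors multiplying $S_0$ are
\[
-2\arctan\Big(\cot\frac\pi{2p}\tanh\frac\theta{2p}\Big),\qquad
\vartheta(\theta)\equiv2\arctan\Big(\tan\frac\pi{2p}\tanh\frac\theta{2p}\Big).
\]
The first is decreasing. The second is increasing, with total variation $2\pi/p$. We may thus take $g=-iS_0'/S_0+\vartheta'$. Since $0\le k_p\le(p-1)/p$, we get
\[
\hat g(\omega)\le\pi k_p(\omega)+\frac{2\pi}p\le\pi\,\frac{p+1}p<2\pi.
\]

In \eqref{ON}, the rational factors have decreasing phases, so we take $g=-iS_T'/S_T$. Two integrations by parts show that $g(\theta)=O(\theta^{-2})$, and \eqref{ST} yields
\[
2\pi-\hat g(\omega)=2\pi\,\frac{1-e^{-\varepsilon|\omega|}}{1+e^{-\pi|\omega|}}\ge c\min(1,|\omega|).\qedhere
\]
\end{proof}

We now return to the particle systems. Choose $a_\pm>0$ with $p=2a_-/a_+>1$, and put
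\be
b=a_+/2,\qquad \theta_j=2\pi y_j/a_+,\qquad G_n\equiv\{y\in\R^n\mid y_1>\dots>y_n\}.
\ee
The scattering function of \cite{HR19} has the representation
\[
u(b;z)=\exp\Big(2i\int_0^\infty\frac{\sinh((a_+-b)t)\sinh((a_--b)t)}{\sinh(a_+t)\sinh(a_-t)}\sin(2tz)\frac{dt}t\Big).
\]
The substitution $a_+t=\pi\omega$ shows that $-u(b;z)=S_0(2\pi z/a_+)$. With ${\rm E}_n$ the eigenfunction of \cite{HR19}, define
\be
(\cF\varphi)(x)\equiv(a_+a_-)^{-n/2}\int_{G_n}{\rm E}_n(b;y,x)\varphi(y)dy,\qquad x\in G_n.
\ee
This operator is unitary on $L^2(G_n)$ \cite{BDKK3}. By duality \cite{BDKK2}, its kernel equals ${\rm E}_n(a_++a_--b;x,y)$. It is therefore a joint eigenfunction in $x$ of the Calogero-Moser Hamiltonians with coupling $b$, which are invariant under $b\to a_++a_--b$ \cite{HR14}. The self-adjoint energy and momentum of the particle system are
\be
H\equiv\cF\,\epsilon\,\cF^*,\qquad P\equiv\cF\Big(m\sum_j\sinh\theta_j\Big)\cF^*,\qquad \epsilon(y)\equiv m\sum_j\cosh\theta_j.
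\ee
Let $y^+\equiv y$ and $y^-\equiv(y_n,\dots,y_1)$. The wave operators are $W_\pm\varphi\equiv\lim_{t\to\pm\infty}e^{itH}(\varphi_t^\pm|_{G_n})$, where
\be
\varphi^\pm_t(x)\equiv(a_+a_-)^{-n/2}\int_{G_n}\exp\Big(\frac{2\pi i\,x\cdot y^\pm}{a_+a_-}-it\epsilon(y)\Big)\varphi(y)dy.
\ee

On the field side, let $\cH_n^{\rm sol}\subset\cH_n$ be the subspace of functions with values in $\C e_+^{\otimes n}$. We view $\varphi\in L^2(G_n)$ as an asymptotic $n$-soliton wave function, with the Jacobian factor for $y\to\theta$ understood. Denote by $\tilde W_+\varphi$ and $\tilde W_-\varphi$ the outgoing and incoming states \eqref{HRs}.

\begin{theorem}\label{Tsol}
The wave operators $W_\pm$ exist, and $\cU\equiv\cF\tilde W_+^*$ is a unitary map from the $n$-soliton sector $\cH_n^{\rm sol}$ of the local sine-Gordon theory onto $L^2(G_n)$. It transforms the energy and momentum of the field theory into $H$ and $P$, and it satisfies $\cU\tilde W_\pm=W_\pm$.
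\end{theorem}

\begin{proof}
Let $\mathsf S$ denote multiplication by $\prod_{j<k}S_0(\theta_j-\theta_k)$ on $L^2(G_n)$. By \eqref{exch} and \eqref{HRs}, the maps $\tilde W_\pm$ are unitary onto $\cH_n^{\rm sol}$, they diagonalize energy and momentum, and $\tilde W_-=\tilde W_+\mathsf S$. So it remains to show that $W_+=\cF$ and $W_-=\cF\mathsf S$.

By \cite[Theorem 2.4]{HR19}, ${\rm E}_n(b;y,x)$ is a sum of $n!$ plane waves in $x$, plus a remainder that is exponentially small in $\min_j(x_j-x_{j+1})$, locally uniformly in $y$. The wave with momenta $y^+$ has coefficient $1$, and the wave with momenta $y^-$ has coefficient $\mathsf S^{-1}$.

Let $\varphi\in C_c^\infty(G_n)$. Choose a compact neighborhood $K\subset G_n$ of the set of velocity vectors $(a_+a_-/2\pi)\nabla\epsilon(y)$, $y\in{\rm supp}\,\varphi$. As $t\to+\infty$, integration by parts shows that the $L^2$-norm of $\varphi_t^+$ outside $tK$ tends to $0$. For the same reason, the contributions of the other plane waves to $\cF(e^{-it\epsilon}\varphi)$ tend to $0$ in $L^2(tK)$. So does that of the remainder, since $tK$ has polynomial volume. Now $\cF(e^{-it\epsilon}\varphi)$ and $\varphi_t^+$ both have norm $\|\varphi\|$. It follows that their difference tends to $0$ in $L^2(G_n)$, whence $W_+=\cF$ by density. For $t\to-\infty$ the same argument singles out the wave with momenta $y^-$, and gives $W_-=\cF\mathsf S$.
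\end{proof}

\appendix
\section{A bound on the pair energy}\label{App}

The following estimate was used in the proof of Theorem \ref{Tall}.

\begin{theorem}\label{Tapp}
Let $g$ be real, even, bounded and integrable, and assume the second inequality in \eqref{adm}. Let $V$ be given by \eqref{V}. For each $\mu>0$ there are $c,C>0$ such that
\be\label{energy}
\sum_{j<k}V(\theta_j-\theta_k)+\mu\sum_{j=1}^n\cosh\theta_j\ge\frac{c\,n^2}{\log^3n}-Cn\log n
\ee
for all $n\ge2$ and all distinct $\theta_1,\dots,\theta_n\in\R$.
\end{theorem}

\begin{proof}
Put $h\equiv\pi/8$. For $0\le y\le h$, write $\cG_y(\theta)\equiv\cG(\theta+iy)$ and $V_y(\theta)\equiv V(\theta+iy)$. From \eqref{Green} we have $0\le\cG_y\le\cG_0$. Fourier transforming the Dirichlet problem solved by $\cG$ gives
\be\label{Ghat}
\hat\cG_y(\omega)=\frac{\pi\sinh((h-y)\omega)}{\omega\cosh(h\omega)},\qquad
\hat V_y(\omega)=\hat\cG_y(\omega)\Big(1-\frac{\hat g(\omega)}{2\pi}\Big)\ge0.
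\ee
In particular, $\int(\cG_0-\cG_y)=\pi y$, so that $V_0\ge V_y-y\|g\|_\infty/2$.

We choose $y=h/n$. Then $V_y(0)\le C\log n$, and Fourier inversion yields
\be\label{pd}
\sum_{j<k}V(\theta_j-\theta_k)\ge\frac1{4\pi}\int_\R\hat V_y(\omega)\Big|\sum_je^{i\omega\theta_j}\Big|^2d\omega-Cn\log n.
\ee
The integral is non-negative. Hence \eqref{energy} holds when $\mu\sum_j\cosh\theta_j\ge n^2$.

Otherwise, all $|\theta_j|$ are at most $\Theta\equiv C\log n$, and we may assume $\Theta\ge1$. For $|\omega|\le1/\Theta$, the real part of $\sum_je^{i\omega\theta_j}$ is then at least $n/2$. Also, $\hat V_y(\omega)\ge c\,\omega^2$ on this interval, by \eqref{adm}, \eqref{Ghat} and $y\le h/2$. The integral in \eqref{pd} is therefore at least $cn^2/\Theta^3$, and \eqref{energy} follows.
\end{proof}

\end{document}
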